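\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\HH}{{\bf H}}
\newcommand{\tR}{{\tilde{\bf R}}}
\newcommand{\hK}{{\hat K}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cH}{{\cal H}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\rank}{\mathrm{rank}\,}
\newcommand{\SWF}{\mathrm{SWF}}

\title{Equivariant maps between $\mathrm{Pin}(2)$-spectra\\
and an additive $10/8$-inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an integer-valued invariant of $\mathrm{Pin}(2)$-spectra which
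obstructs equivariant maps and is additive under smash products.
It is the valuation of a lattice over the $2$-adic Gaussian integers.
Applied to Seiberg-Witten theory, it gives a homomorphism
$\bar\kappa$ from the homology cobordism group of homology $3$-spheres onto $\Z$
such that
$b_2^+(W)\ge-\sign(W)/8+\bar\kappa(Y_0)-\bar\kappa(Y_1)$
for every spin cobordism $W$ from $Y_0$ to $Y_1$.
Manolescu's invariant $\kappa$, which is not additive, satisfies
$0\le\kappa-\bar\kappa\le3$.
As a consequence the excess in the $10/8$-inequality of a closed manifold is
bounded below by a sum of local contributions. This proves the
$11/8$-inequality for spin manifolds containing enough disjoint Milnor fibers.
\end{abstract}

\section{Introduction}

Let $G=\mathrm{Pin}(2)=S^1\cup jS^1$, a subgroup of the unit quaternions, and let
$C$ be the cyclic subgroup of order $4$ generated by $j$.
Let $\tR$ be the real line on which $S^1$ acts trivially and $j$ acts by $-1$.
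The group $G$ acts on $\HH$ by left multiplication.
We write $S^U$ for the one-point compactification of a representation $U$.

A finite $G$-spectrum is a formal desuspension $E=\Sigma^{-U}X$ of a pointed
finite $G$-complex. We denote its Spanier-Whitehead dual by $DE$, and its
geometric $C$-fixed points by $\Phi E=\Sigma^{-U^C}X^C$.
A stable $G$-map $f$ is called \emph{local} if $\Phi f$ is a stable equivalence.
We call $E$ \emph{admissible} if it is connected to $S^0$ by a chain of local
maps, pointing in either direction.
The spheres $S^{\tR}$ and $S^{\HH}$ are admissible, and so are smash products
and duals of admissible spectra.
Another example is the cofiber $\widetilde G$ of $G_+\to S^0$.

Furuta's $10/8$-theorem \cite{Furuta} rests on the fact that a local map
$S^{p\HH}\to S^{q\tR}$ can exist only if $2p\le q$.
The proof evaluates a degree in equivariant $K$-theory at the element $j$.
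Furuta and Kametani \cite{FK} refined this degree by using $KO$-theory, and
extended it to sphere bundles over tori.
For $4$-manifolds with boundary one has to replace the spheres by general
admissible spectra $E$.
A class $y\in K_G^0(E)$ can be restricted to $\Phi E\simeq S^0$ and evaluated at
$j$. This gives a number $\chi(y)\in\Q(i)$, defined up to an overall sign.
Let $v$ be the valuation with $v(1-i)=1$, so that $v(2)=2$, and put
$$
k(E)=\min\{\,v(\chi(y))\mid y\in K_G^0(E)\,\}.
$$
Up to normalization this is the invariant of Manolescu \cite{M-K}.
It is subadditive under smash products, but it is not additive.
For example $k(\widetilde G)=2$ and $k(D\widetilde G)=0$.
Our first theorem says that $k$ is within a universal distance of an additive
invariant which still takes integer values.

\begin{theorem}\label{main1}
To each admissible spectrum $E$ one can attach an integer $\bar k(E)$ with the
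following properties.
\begin{enumerate}
\item $\bar k(E\wedge E')=\bar k(E)+\bar k(E')$ and $\bar k(DE)=-\bar k(E)$.
Moreover $\bar k(S^{\tR})=1$ and $\bar k(S^{\HH})=2$.
\item If there is a local map $f:E\to E'$, then $\bar k(E)\le\bar k(E')$.
The inequality is strict if $f$ induces zero on non-equivariant $K$-theory with
$\Z/2$ coefficients.
\item $\bar k(E)\le k(E)\le\bar k(E)+3$.
\end{enumerate}
\end{theorem}

Seiberg-Witten Floer spectra are admissible up to a formal shift, so
Theorem~\ref{main1} produces an invariant of $3$-manifolds.
Let $\Theta^3_{\Z}$ be the homology cobordism group of oriented integral
homology $3$-spheres, and let $\kappa$ be the invariant of \cite{M-K}.
All manifolds below are smooth, compact, connected and oriented.

\begin{theorem}\label{main2}
To each spin rational homology $3$-sphere $Y$ one can attach a rational number
$\bar\kappa(Y)$ with the following properties.
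\begin{enumerate}
\item $\bar\kappa(Y\sharp Y')=\bar\kappa(Y)+\bar\kappa(Y')$ and
$\bar\kappa(-Y)=-\bar\kappa(Y)$.
\item Every spin cobordism $W$ from $Y_0$ to $Y_1$ satisfies
$$
b_2^+(W)\ge-\frac{\sign(W)}8+\bar\kappa(Y_0)-\bar\kappa(Y_1).
$$
\item $\bar\kappa(Y)\le\kappa(Y)\le\bar\kappa(Y)+3$.
\item On integral homology spheres, $\bar\kappa$ induces a surjective
homomorphism $\Theta^3_{\Z}\to\Z$. We have $\bar\kappa(\Sigma(2,3,7))=0$ and
$\bar\kappa(\Sigma(2,3,11))=1$.
\end{enumerate}
\end{theorem}

Parts 1 and 3 determine $\kappa$ on connected sums, with an error that does not
depend on the summands or on their number.

\begin{corollary}\label{cor1}
For spin rational homology spheres $Y_1,\dots,Y_r$ we have
$$
0\le\kappa(Y_1\sharp\cdots\sharp Y_r)-\sum_{m=1}^r\bar\kappa(Y_m)\le3 .
$$
In particular $\kappa(Y)+\kappa(-Y)\le6$ for every $Y$, and
$\kappa(\sharp^nY)/n$ converges to $\bar\kappa(Y)$.
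For an integral homology sphere this limit is an integer.
\end{corollary}

\begin{remark}
Manolescu \cite{M-K} proved the inequality of Theorem~\ref{main2} with $\kappa$
in place of $\bar\kappa$, up to an additive constant, and J.~Lin \cite{Lin} gave
a version in $KO$-theory. These invariants are not homomorphisms.
They have been estimated or computed for Seifert and almost rational plumbed
manifolds by Ue \cite{Ue}, by Dai, Sasahira and Stoffregen \cite{DSS}, and by
Hakamada \cite{Hakamada}.
The Neumann-Siebenmann invariant $\bar\mu$ satisfies inequalities of the same
type (see \cite{FF}, \cite{Ue}), but it is defined only for plumbed manifolds.

Homomorphisms $\Theta^3_{\Z}\to\Z$ are known from the work of Fr{\o}yshov
\cite{Froyshov} and of Dai, Hom, Stoffregen and Truong \cite{DHST}.
To our knowledge none of them is known to satisfy a $10/8$-inequality for
indefinite cobordisms.
The homomorphism $\bar\kappa$ differs from the Fr{\o}yshov invariant $\delta$.
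Indeed $|\kappa+\bar\mu|\le2$ for Seifert homology spheres \cite{Ue}, and hence
$|\bar\kappa+\bar\mu|\le2$, whereas $\delta+\bar\mu$ is unbounded on them
\cite{St-sum}.
Furuta's theorem and the Hahn-Banach theorem would give some real-valued
homomorphism satisfying part 2 of Theorem~\ref{main2}. That argument gives
neither integrality, nor a way to compute, nor part 3.
\end{remark}

Additivity allows us to localize the $10/8$-inequality.
If the boundary of a spin $4$-manifold $W$ is a rational homology sphere, put
$$
s(W)=b_2^+(W)+\frac{\sign(W)}8+\bar\kappa(\partial W).
$$

\begin{theorem}\label{main3}
We always have $s(W)\ge0$.
If a closed spin $4$-manifold $X$ contains disjoint codimension-zero
submanifolds $W_1,\dots,W_r$, each bounded by a rational homology sphere, then
$$
b_2^+(X)\ge-\frac{\sign(X)}8+\sum_{m=1}^r s(W_m).
$$
\end{theorem}

Let $M$ be the Milnor fiber of $x^2+y^3+z^7$, with its complex orientation.
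Recall that the bounding genus of a homology sphere, introduced by Matsumoto
\cite{Matsumoto}, is the least $r$ such that it bounds a spin manifold whose
intersection form is a sum of $r$ hyperbolic planes.

\begin{corollary}\label{cor2}
\begin{enumerate}
\item If a closed spin $4$-manifold $X$ contains $n$ disjoint copies of $M$,
compatibly with the orientations, then $b_2^+(X)\ge-\sign(X)/8+n$.
In particular, if $0\le-\sign(X)\le16n$, then
$b_2(X)\ge\frac{11}8|\sign(X)|$.
\item The connected sum of $n$ copies of $K3$ contains $n$ such copies of $M$,
and no more.
\item The bounding genus of $\sharp^n\Sigma(2,3,11)$ is $n$.
\end{enumerate}
\end{corollary}

We do not prove the $11/8$-conjecture.
For a closed manifold about which nothing else is known, the best bound remains
that of Hopkins, Lin, Shi and Xu \cite{HLSX}. They also construct local maps
$S^{p\HH}\to S^{(2p+4)\tR}$ for all $p\ge2$. So no additive invariant which is
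monotone under local maps can have a better slope than $\bar k$.

The idea behind $\bar k$ is that a theory with products and duality over a
discrete valuation ring gives an additive invariant. This is the familiar
mechanism behind $\delta$ and behind the invariant $\Upsilon$ of \cite{OSS}.
Evaluation at $j$ does not by itself give such a theory, because the K\"unneth
formula fails for $K_G$. We repair it with a four-cell spectrum, modeled on
Carlson's modules $L_\zeta$ \cite{Carlson}.

In Section~\ref{sec-theory} we define a cohomology theory $h^*$ with values in
modules over $\Z_2[i]$.
In Section~\ref{sec-properties} we show that its reduction modulo $1-i$ is
non-equivariant, and we study induced spectra and the representation $\tR$.
Products are constructed in Section~\ref{sec-products}, and duality is proved in
Section~\ref{sec-duality}.
Section~\ref{sec-proof1} contains the proof of Theorem~\ref{main1}, and
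Section~\ref{sec-proof2} contains the proofs of Theorems~\ref{main2} and
\ref{main3} and of Corollary~\ref{cor2}.

\section{Equivariant $K$-theory over the Gaussian integers}\label{sec-theory}

Let $\hK$ be the $2$-completed periodic complex $K$-theory spectrum.
For a compact Lie group $\Gamma$, a \emph{$\Gamma$-module} will mean a
$\hK$-module spectrum with a $\Gamma$-action in the Borel sense, that is, a
functor from $B\Gamma$ to $\hK$-modules. Tensor products are taken over $\hK$.
For a $\Gamma$-module $R$ and a finite $\Gamma$-spectrum $X$ we put
$$
R_\Gamma^*(X)=\pi_{-*}F(X,R)^{h\Gamma}.
$$
These groups are graded by $\Z/2$ through Bott periodicity.
We use the following standard facts.
\begin{itemize}
\item For a closed subgroup $\Gamma'$ we have
$R_\Gamma^*(\Gamma_+\wedge_{\Gamma'}Y)=R^*_{\Gamma'}(Y)$.
\item For a complex representation $U$ there is a Thom isomorphism
$R_\Gamma^*(X\wedge S^U)\cong R_\Gamma^*(X)$.
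If $U$ is a character $L$, the inclusion $S^0\to S^L$ induces multiplication by
$1-L$.
\item A map of $\Gamma$-modules is an equivalence if it is an equivalence of the
underlying spectra.
\item $\hK_\Gamma^*(X)$ is the completion of $K_\Gamma^*(X)$ at the ideal
generated by $2$ and the augmentation ideal \cite{AS}.
For $\Gamma=C$ it is $K_C^*(X)\otimes\Z_2$.
\end{itemize}
For $x\in\hK_\Gamma^0(S^0)$ let $\hK/x$ be the cofiber of $x:\hK\to\hK$.
We write $K(1)=\hK/2$, so that $K(1)^*$ is $K$-theory with $\Z/2$ coefficients.
The next lemma is well known (cf.\ \cite[Chapter V]{EKMM}).

\begin{lemma}\label{quotient}
Let $\Gamma$ be $U(1)$ or the trivial group, and let $x\ne0$.
Then multiplication by $x$ is null on the $\Gamma$-module $\hK/x$, and there is
a map of $\Gamma$-modules $\hK/x\otimes\hK/x\to\hK/x$ for which $1$ is a left
unit.
\end{lemma}
\begin{proof}
The ring $\hK_\Gamma^*(S^0)$ is $\Z_2[[1-L]]$ or $\Z_2$. It is a domain and lies
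in even degree. Hence $(\hK/x)_\Gamma^1(S^0)=0$, and a self-map of $\hK/x$ is
determined by its restriction to $\hK$. This proves the first claim.
The module $\hK/x\otimes\hK/x$ is the cofiber of $x$ on $\hK/x$, so the inclusion
of $1\otimes\hK/x$ has a retraction.
\end{proof}

We shall never need these products to be associative or commutative.

Let $T$ be a second copy of $U(1)$, with standard character $\lambda$.
Embed $C$ in $T$ by $j\mapsto i$. We use two modules:
\begin{itemize}
\item the $T$-module $B=\hK/(1+\lambda^2)$;
\item the $G$-module $A$ obtained by pulling back $\hK/(1+L)$ along
$G\to\{\pm1\}\subset U(1)$.
\end{itemize}
Both carry products by Lemma~\ref{quotient}.
Both restrict to the $C$-module $\hK/(1+\lambda^2)$, which we also call $B$.
On $C_2=\{\pm1\}\subset C$ this module is $K(1)$ with the trivial action.
Put
$$
\cO=\Z_2[i],\qquad\varpi=1-i .
$$
The ring $\cO$ is a discrete valuation ring with uniformizer $\varpi$ and residue
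field $\Z/2$. Letting $i$ act as $\lambda$, we make $B_T^*$ and $B_C^*$ of finite
spectra into finitely generated $\cO$-modules.
We have $B_T^0(S^0)=\cO$ and $B_T^1(S^0)=0$.
The groups $B_C^0(S^0)$ and $B_C^1(S^0)$ are the cokernel and the kernel of
$1+\lambda^2$ on $\Z_2[\lambda]/(\lambda^4-1)$. Both are free $\cO$-modules of
rank one.

For a compact Lie group $\Gamma$ let $\widetilde\Gamma$ be the cofiber of
$\Gamma_+\to S^0$. Put
$$
I=\widetilde C\wedge S^{-\tR},\qquad N=G_+\wedge_C I .
$$
The surjection $C\to S(\tR)$ induces a $C$-map $\gamma_0:I\to S^0$, and
$\Phi\gamma_0$ is an equivalence. Let $\gamma:N\to S^0$ be the adjoint $G$-map.

\begin{definition}
For a finite $G$-spectrum $X$ we put
$$
h^*(X)=A_G^*(X\wedge N)=B_C^*(X\wedge I)=B_T^*(T_+\wedge_C(X\wedge I)),
$$
and we let $\ell^*(X)$ be the quotient of $h^*(X)$ by its torsion.
We write $g=\gamma^*(1)=\gamma_0^*(1)\in h^0(S^0)$.
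\end{definition}

The $\cO$-module $h^*(X)$ depends only on the $C$-spectrum underlying $X$.
The theory $B_C^*\otimes\Q$ vanishes on spectra induced from $C_2$, so it factors
through the geometric fixed points. This gives a natural isomorphism
\begin{equation}\label{localization}
h^*(X)\otimes\Q\cong B_C^*(S^0)\otimes H^*(\Phi X;\Q).
\end{equation}
For $X=S^0$ it sends $g$ to $1$. In particular
\begin{equation}\label{rank}
\rank_{\cO}\,h^*(X)=2\dim H^*(\Phi X;\Q).
\end{equation}

\section{Some properties of $h^*$}\label{sec-properties}

For a finite $T$-spectrum $Z$, the cofibration $T_+\to S^0\to S^\lambda$ gives an
exact sequence
\begin{equation}\label{gysin}
\cdots\to B_T^*(Z)\xrightarrow{\ \varpi\ }B_T^*(Z)\xrightarrow{\ r\ }
K(1)^*(Z)\xrightarrow{\ \partial\ }B_T^{*+1}(Z)\to\cdots,
\end{equation}
where $r$ forgets the action. We put
$$
\bar h^*(X)=K(1)^*(T_+\wedge_C(X\wedge I)).
$$
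Then \eqref{gysin} is an exact couple formed by $h^*(X)$ and $\bar h^*(X)$.
The reason for the choice of $I$ is the following lemma. Its proof uses the
action of $G$, and not only that of $C$.

\begin{lemma}\label{reduction}
There is an isomorphism $\bar h^*(X)\cong K(1)^*(X)\oplus K(1)^{*+1}(X)$, natural
for maps of finite $G$-spectra.
Hence, if a $G$-map $f:X\to X'$ induces zero on $K(1)^*$, then it induces zero on
$\bar h^*$, and $f^*h^*(X')\subset\varpi h^*(X)$.
\end{lemma}
\begin{proof}
Regard $T$ as a free $C$-complex with vertex set $C$ and four edges.
The space $\widetilde C\wedge T_+$ is the cofiber of the projection
$(T\times C)_+\to T_+$. The projection maps the diagonal copy of $C$ bijectively
onto the vertices. After collapsing both, we see that $\widetilde C\wedge T_+$ is
the cofiber of a map $\Sigma C_+\to\Sigma C_+$.
The circle $T\times\{1\}$ runs once over each edge, so this map is
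$1+j+j^2+j^3$.

Now induce up to $G$. The element $j^2=-1$ lies in the identity component of $G$.
Therefore $J=G_+\wedge_C(\widetilde C\wedge T_+)$ is the cofiber of the stable
self-map $2(1+j)$ of $\Sigma G_+$.
Give $K(1)$ the trivial $G$-action. Since $2$ is null on $K(1)$, we obtain an
equivalence of $G$-modules
$$
F(J,K(1))\simeq\Sigma^{-1}F(G_+,K(1))\oplus\Sigma^{-2}F(G_+,K(1)).
$$
The spectrum $T_+\wedge_C(X\wedge I)$ is the homotopy orbit spectrum of the
$G$-action on $X\wedge S^{-\tR}\wedge J$. So $\bar h^*(X)$ is the value on
$X\wedge S^{-\tR}$ of the theory defined by $F(J,K(1))$. The module $F(G_+,K(1))$
defines non-equivariant $K(1)$-cohomology, and the first claim follows.
The second follows from \eqref{gysin}.
\end{proof}

The hypothesis on $f$ holds in particular when the underlying non-equivariant
stable map is divisible by $2$. This condition is preserved by taking duals and
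by smashing with any spectrum.

\begin{lemma}\label{induced}
If $X=G_+\wedge_{S^1}Z$ for a finite $S^1$-spectrum $Z$, then
$\varpi h^*(X)=0$.
\end{lemma}
\begin{proof}
As a $C$-spectrum, $X$ is $C_+\wedge_{C_2}Z$. Up to a shift we therefore have
$h^*(X)=K(1)_{C_2}^*(Z\wedge\widetilde C)$. Here $\varpi$ acts as $1-L$, where
$L$ is the standard character of $S^1$.
As a $C_2$-spectrum, $\widetilde C$ is $\widetilde{C_2}\vee\Sigma(C_2)_+$.
On the cohomology of the second summand $L$ acts as $1$.

The first summand contributes $K(1)_{S^1}^*(Z\wedge J')$, where
$J'=S^1_+\wedge_{C_2}\widetilde{C_2}$ is the cofiber of the squaring map
$S(L)_+\to S(L^2)_+$.
By the Thom isomorphism, $F(J',\hK)$ is the fiber of a map of $S^1$-modules
$$
\hK/(1-L^2)\to\hK/(1-L)
$$
which preserves $1$. Such a map is unique up to homotopy, because
$(\hK/(1-L))_{S^1}^1(S^0)=0$.
The octahedral axiom, applied to $1-L^2=(1-L)(1+L)$, then gives
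$F(J',\hK)\simeq\hK/(1+L)$.
Hence $F(J',K(1))\simeq\hK/2\otimes\hK/(1+L)$.
By Lemma~\ref{quotient} both $2$ and $1+L$ are null on this module, and so is
$1-L$.
\end{proof}

Let $a:S^0\to S^{\tR}$ be the inclusion.

\begin{lemma}\label{sign}
\begin{enumerate}
\item The map $a^*$ sends $\ell^*(X\wedge S^{\tR})$ isomorphically onto
$\varpi\ell^*(X)$.
\item There is a natural $\cO$-linear isomorphism $u:\ell^*(X)\to\ell^{*+1}(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{localization}, $a^*$ is injective on $\ell^*$.
Since $a$ is non-equivariantly null, Lemma~\ref{reduction} gives
$$
a^*\ell^*(X\wedge S^{2\tR})\subset\varpi\ell^*(X\wedge S^{\tR}),\qquad
a^*\ell^*(X\wedge S^{\tR})\subset\varpi\ell^*(X).
$$
As a representation of $C$, $2\tR$ is $\lambda^2$, and its Euler class is
$1-i^2=2$. So the composite of the two maps has image
$2\ell^*(X)=\varpi^2\ell^*(X)$. This proves part 1.

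For part 2, dualize $S(\tR)_+\to S^0\to S^{\tR}$ to get a cofiber sequence of
$C$-spectra
$$
S^0\longrightarrow(C/C_2)_+\longrightarrow S^{1-\tR}.
$$
The first map is the transfer. It pulls $1\in B_C^0((C/C_2)_+)$ back to
$1+\lambda^2=0$. Hence $1$ is the pull-back of a class
$\varepsilon\in B_C^0(S^{1-\tR})$.
Non-equivariantly $\varepsilon$ is nonzero, so it is the generator of
$K(1)^0(S^0)$.
Left multiplication by $\varepsilon$ is then an equivalence of $C$-modules
$B\to F(S^{1-\tR},B)$. It gives a natural $\cO$-linear isomorphism
$\theta:h^*(X)\to h^{*+1}(X\wedge S^{\tR})$. Put $u=\varpi^{-1}a^*\theta$.
\end{proof}

\section{Construction of the products}\label{sec-products}

The product of $A$ gives classes on $X\wedge X'\wedge N\wedge N$.
We must return from $N\wedge N$ to $N$ without losing a power of $\varpi$.
We do this by counting ranks in the Bockstein spectral sequence.

The map $d=r\partial$ is a natural differential on $\bar h^*(X)$.
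Let $\cH(X)$ be its homology, a vector space over $\Z/2$.
Decomposing $h^*(X)$ into cyclic modules, we see that
\begin{equation}\label{count}
\dim\cH(X)=\rank_{\cO}\,h^*(X)+2t,
\end{equation}
where $t$ is the number of summands $\cO/\varpi^m$ with $m\ge2$.
If $t=0$, then every $d$-cycle lifts to $h^*(X)$. Indeed, in that case
$\varpi h^*(X)\cap\ker\varpi=0$, so $d\bar x=0$ implies $\partial\bar x=0$.

Put $P=DN$, and let $D\gamma:S^0\to P$ be the dual of $\gamma$.

\begin{lemma}\label{double}
For every finite $G$-spectrum $X$ we have $\dim\cH(X\wedge P)\le2\dim\cH(X)$.
If equality holds, then $(D\gamma)^*:\cH(X\wedge P)\to\cH(X)$ is surjective.
\end{lemma}
\begin{proof}
Let $V\subset\HH$ be the plane spanned by $j$ and $k$, on which $G$ acts by
conjugation. The action on the unit circle $S(V)$ is transitive, and the
stabilizer of $j$ is $C$. Thus $G/C=S(V)$. We also have $G/S^1=S(\tR)$.
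Apply the octahedral axiom to $G_+\to(G/S^1)_+\to S^0$ and to
$G_+\to(G/C)_+\to S^0$. We get cofiber sequences
\begin{equation}\label{cofibers}
G_+\wedge_{S^1}S^L\to\widetilde G\to S^{\tR},\qquad
N\wedge S^{\tR}\to\widetilde G\to S^V .
\end{equation}
The composite $N\wedge S^{\tR}\to\widetilde G\to S^{\tR}$ is
$\gamma\wedge S^{\tR}$.

Non-equivariantly $\widetilde G\simeq S^1\vee S^2\vee S^2$.
The map $\widetilde G\to S^{\tR}$ has a non-equivariant section, so the
connecting map of the first sequence is non-equivariantly null.
The map $\widetilde G\to S^V$ is the unreduced suspension of $G\to G/C$, which is
a double covering on each circle of $G$. So this map is non-equivariantly
divisible by $2$ as a stable map.

Put $P_1=D\widetilde G\wedge S^{\tR}$. Then $D\gamma$ factors as
$S^0\to P_1\to P$.
Dualize \eqref{cofibers} and smash with $X\wedge S^{\tR}$.
By Lemma~\ref{reduction} the long exact sequences break up into short exact
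sequences of complexes
\begin{gather*}
0\to\bar h^*(X')\to\bar h^*(X\wedge P_1)\to\bar h^*(X)\to0,\\
0\to\bar h^*(X\wedge S^{1+\tR-V})\to\bar h^*(X\wedge P)\to
\bar h^*(X\wedge P_1)\to0,
\end{gather*}
where $X'=X\wedge S^{\tR}\wedge D(G_+\wedge_{S^1}S^L)$.

The subgroup $S^1$ has finite index in $G$, so $X'$ is induced from $S^1$.
By Lemma~\ref{induced} and \eqref{count} we have $\cH(X')=0$. Hence
$\cH(X\wedge P_1)\to\cH(X)$ is an isomorphism.
As a representation of $C$, $V$ is $\R\oplus\tR$. Hence
$\cH(X\wedge S^{1+\tR-V})\cong\cH(X)$.
Both claims now follow from the homology exact sequence of the second short
exact sequence.
\end{proof}

\begin{proposition}\label{product}
There is a biadditive product
$$
*:h^0(X)\times h^0(X')\to h^0(X\wedge X'),
$$
natural for $G$-maps in each variable, such that $g*g=g$.
\end{proposition}
\begin{proof}
The circle $S(V)$ has two $C$-fixed points, so $\Phi N$ and $\Phi P$ are both
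$S^0\vee S^0$. By \eqref{rank}, $h^*(P\wedge P)$ has rank $8$.
By Lemma~\ref{reduction}, $\bar h^*(S^0)$ has dimension $2$.
So \eqref{count} and Lemma~\ref{double} give
$$
8\le\dim\cH(P\wedge P)\le2\dim\cH(P)\le4\dim\cH(S^0)\le8 .
$$
Equality therefore holds everywhere. This has three consequences.
\begin{itemize}
\item $\cH(S^0)=\bar h^*(S^0)=h^*(S^0)/\varpi h^*(S^0)$.
\item $(D\gamma\wedge D\gamma)^*:\cH(P\wedge P)\to\cH(S^0)$ is surjective.
\item Every $d$-cycle in $\bar h^*(P\wedge P)$ lifts to $h^*(P\wedge P)$.
\end{itemize}
By Nakayama's lemma, $(D\gamma\wedge D\gamma)^*:h^*(P\wedge P)\to h^*(S^0)$ is
surjective. Choose
$$
\mu\in h^0(P\wedge P)=A_G^0(P\wedge P\wedge N)
\quad\text{with}\quad(D\gamma\wedge D\gamma)^*\mu=g .
$$

Given $x\in A_G^0(X\wedge N)$ and $x'\in A_G^0(X'\wedge N)$, the product of $A$
gives a class
$$
(x\cdot x')\cdot\mu\in
A_G^0\bigl(X\wedge X'\wedge(N\wedge N)\wedge(P\wedge P)\wedge N\bigr).
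$$
Define $x*x'$ to be its pull-back along the coevaluation
$S^0\to(N\wedge N)\wedge(P\wedge P)$. This is biadditive and natural.
If $x=x'=\gamma^*(1)$, then $(x\cdot x')\cdot\mu$ is the pull-back of $\mu$ along
$\gamma\wedge\gamma$, since $1$ is a left unit.
The coevaluation followed by $\gamma\wedge\gamma$ is $D\gamma\wedge D\gamma$.
Hence $g*g=g$.
\end{proof}

\section{Duality}\label{sec-duality}

For a finite $T$-spectrum $Z$, the product of $B$ and the coevaluation
$S^0\to Z\wedge DZ$ define an $\cO$-bilinear pairing
$$
B_T^*(Z)\times B_T^*(DZ)\to B_T^*(S^0)=\cO .
$$
It vanishes on classes of opposite parity, and it satisfies
$\langle f^*x,y\rangle=\langle x,(Df)^*y\rangle$ for every $T$-map $f$.

\begin{lemma}\label{perfect}
This pairing is perfect modulo torsion.
\end{lemma}
\begin{proof}
The map $r$ of \eqref{gysin} carries the pairing to the analogous pairing
$K(1)^*(Z)\times K(1)^*(DZ)\to\Z/2$. The latter is perfect for spheres, and hence
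for all finite spectra by induction on the cells. Let $n$ be the common dimension
of the two spaces.

Let $\rho$ be the rank of $B_T^*(Z)$, and let $\tau$ be the number of its cyclic
torsion summands. Define $\rho'$ and $\tau'$ in the same way for $DZ$.
By \eqref{gysin} we have $n=\rho+2\tau=\rho'+2\tau'$.
The image of $r$ in $K(1)^*(Z)$ has dimension $\rho+\tau$, and the image of the
torsion has dimension $\tau$. The same holds for $DZ$ with primes.

Torsion classes pair trivially with everything, so
$$
\tau+(\rho'+\tau')\le n,\qquad\tau'+(\rho+\tau)\le n .
$$
The left-hand sides add up to $2n$, so both are equalities.
Thus, on each side, the annihilator of the image of $r$ is exactly the image of
the torsion on the other side. This says that the pairing of the torsion-free
quotients is perfect modulo $\varpi$. Hence it is perfect.
\end{proof}

\begin{proposition}\label{duality}
There is a perfect $\cO$-bilinear pairing $\ell^0(X)\times\ell^0(DX)\to\cO$ which
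satisfies $\langle f^*x,y\rangle=\langle x,(Df)^*y\rangle$ for every $G$-map $f$.
\end{proposition}
\begin{proof}
We first show that $D\widetilde C\wedge S^\lambda\simeq\widetilde C$.
The spectrum $D\widetilde C$ is the fiber of the transfer $S^0\to C_+$. So
$D\widetilde C\wedge S^\lambda$ is the fiber of a map
$S^\lambda\to S^\lambda\wedge C_+\simeq\Sigma^2C_+$.
On the other hand $\widetilde C$ is the $1$-skeleton of $S^\lambda$, and so it is
the fiber of the collapsing map $S^\lambda\to\Sigma^2C_+$.
Stable $C$-maps $S^\lambda\to\Sigma^2C_+$ are classified by their degree on one
wedge summand, and both maps have degree $\pm1$. Their fibers are therefore
equivalent.

It follows that $DI\simeq I\wedge S^{\lambda^2-\lambda}$.
Take $Z=T_+\wedge_C(X\wedge I)$. The Wirthm\"uller isomorphism
\cite[Chapter II]{LMS} gives a natural equivalence
$$
DZ\simeq T_+\wedge_C\Sigma^{-1}(DX\wedge DI).
$$
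Together with the Thom isomorphism, it identifies $B_T^*(DZ)$ with
$h^{*+1}(DX)$, naturally and $\cO$-linearly.
By Lemma~\ref{perfect} we obtain a natural perfect pairing
$\ell^0(X)\times\ell^1(DX)\to\cO$.
Compose it with the isomorphism $u$ of Lemma~\ref{sign}.
\end{proof}

\section{Proof of Theorem~\ref{main1}}\label{sec-proof1}

Let $E$ be admissible. By \eqref{localization}, a chain of local maps from $S^0$
to $E$ induces an isomorphism $h^*(S^0)\otimes\Q\cong h^*(E)\otimes\Q$, and up to
sign it does not depend on the chain. We write $x_E$ for the image of $x$.
Then $h^0(E)\otimes\Q=\Q_2(i)\,g_E$.

\begin{definition}
The integer $\bar k(E)$ is defined by
$\ell^0(E)=\varpi^{\bar k(E)}\cO\,g_E$.
\end{definition}

\emph{Part 2.}
A local map $f:E\to E'$ sends $g_{E'}$ to $\pm g_E$, and it sends $\ell^0(E')$
into $\ell^0(E)$. Hence $\bar k(E)\le\bar k(E')$.
If $f$ induces zero on $K(1)^*$, then the image lies in $\varpi\ell^0(E)$ by
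Lemma~\ref{reduction}, and the inequality is strict.

\medskip
\emph{Part 1.}
Lemma~\ref{sign} gives
\begin{equation}\label{shift}
\bar k(E\wedge S^{\tR})=\bar k(E)+1 .
\end{equation}
As a representation of $C$, $\HH$ is $\lambda\oplus\lambda^{-1}$, with Euler
class $(1-i)(1+i)=2$. Hence $\bar k(E\wedge S^{\HH})=\bar k(E)+2$.

We next prove
\begin{equation}\label{subadditive}
\bar k(E\wedge E')\le\bar k(E)+\bar k(E').
\end{equation}
By \eqref{shift} we may assume that $\bar k(E)=2m$ and $\bar k(E')=2m'$ are even.
Since $\varpi^2\cO=2\cO$, there are classes $x\in h^0(E)$ and $x'\in h^0(E')$
which are rationally equal to $2^mg_E$ and $2^{m'}g_{E'}$.
By Proposition~\ref{product} and naturality along the chains of local maps,
$g_E*g_{E'}=\pm g_{E\wedge E'}$.
So the integral class $x*x'$ is rationally equal to
$\pm2^{m+m'}g_{E\wedge E'}$. This proves \eqref{subadditive}.

Since $g$ is an integral class, $\bar k(S^0)\le0$.
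By \eqref{subadditive}, $\bar k(S^0)\le2\bar k(S^0)$. Hence $\bar k(S^0)=0$, and
we obtain the stated values on $S^{\tR}$ and $S^{\HH}$.

By naturality, the pairing of Proposition~\ref{duality} satisfies
$\langle g_E,g_{DE}\rangle=\pm\langle g,g\rangle$. As the pairing is perfect,
$$
\bar k(E)+\bar k(DE)+v(\langle g,g\rangle)=0 .
$$
The case $E=S^0$ shows that the last term is zero. Thus
$\bar k(DE)=-\bar k(E)$.
Applying \eqref{subadditive} to $DE$ and $DE'$ now gives the reverse of
\eqref{subadditive}.

\medskip
\emph{Part 3.}
For a finite $C$-spectrum $Y$ with $\Phi Y\simeq S^0$, localization at
$\lambda=i$ gives a map $\chi:\hK_C^0(Y)\to\Q_2(i)$ extending the one in the
Introduction.
The group $\hK_G^0(E)$ is generated by $K_G^0(E)$ over the completed
representation ring, on which the character at $j$ takes values in $\Z_2$.
So we may compute $k(E)$ from $\hK_G^0(E)$.

A class $y\in\hK_G^0(E)$ gives a class $\gamma^*(y\cdot1)\in h^0(E)$ which is
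rationally equal to $\pm\chi(y)g_E$. Hence $\bar k(E)\le k(E)$.

For the other inequality, let $\beta:B_C^1(Y)\to\hK_C^0(Y)$ be the boundary map
of the cofibration defining $B$. Its image is the kernel of $1+\lambda^2$.
Choose $q\in B_C^1(S^0)$ with $\beta q=1-\lambda^2$, so that $\chi(\beta q)=2$.
The restriction of $q$ to $C_2$ lies in $K(1)^1_{C_2}(S^0)=0$. Therefore $q$ is
in the image of $a^*$, and so is $\gamma_0^*q\in h^1(S^0)$.
By Lemma~\ref{reduction} we can write $\gamma_0^*q=\varpi g'$ with
$g'\in h^1(S^0)$. Then $v(\chi(\beta g'))=1$.

Because $u$ is a natural isomorphism, $\ell^1(E)$ contains
$\varpi^{\bar k(E)}\cO\,g'_E$.
Apply $\beta$, and restrict along $S^0\to\widetilde C$. We find that
\begin{equation}\label{values}
\chi\bigl(\hK_C^0(E\wedge S^{-\tR})\bigr)\supset\varpi^{n}\cO,
\qquad n=\bar k(E)+1 .
\end{equation}

The tangent bundle of $G/C=S(V)$ is the product bundle with fiber $\tR$.
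So the dual of $(G/C)_+\to S^0$ is a $G$-map $S^0\to(G/C)_+\wedge S^{-\tR}$.
It induces
$$
\mathrm{tr}:\hK_C^0(E\wedge S^{-\tR})
=\hK_G^0(E\wedge(G/C)_+\wedge S^{-\tR})\to\hK_G^0(E).
$$
We claim that
\begin{equation}\label{trace}
\chi(\mathrm{tr}\,y)=\pm\chi(y)\pm\overline{\chi(y)},
\end{equation}
with signs independent of $y$.
By naturality it suffices to treat $E=S^0$.
On geometric $C$-fixed points the above $G$-map is $S^0\to S^0\vee S^0$, with
degree $\pm1$ on each summand. The summands correspond to the cosets $C$ and
$iC$. The first contributes $\chi(y)$. The second contributes the value of $y$ at
$i^{-1}ji=j^{-1}$, which is $\overline{\chi(y)}$. This proves \eqref{trace}.

For either sign, the least valuation of $c\pm\bar c$ with $c\in\varpi^n\cO$ is
$2\lfloor n/2\rfloor+2$.
By \eqref{values} and \eqref{trace} we conclude that
$k(E)\le n+2=\bar k(E)+3$. \qed

\section{Proof of Theorems~\ref{main2} and \ref{main3}}\label{sec-proof2}

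A \emph{space of type SWF at level $m$} is a pointed finite $G$-complex $X$ such
that $X^{S^1}$ is $G$-homotopy equivalent to $S^{m\tR}$ and $G$ acts freely on
$X\setminus X^{S^1}$.
Such a space is admissible, because $X^C=(X^{S^1})^C$ and so the maps
$S^0\to S^{m\tR}\to X$ are local.
A triple $(X,m,n)$ with $n\in\Q$ stands for the formal desuspension
$\Sigma^{-m\tR}\Sigma^{-n\HH}X$. A map between triples is a stable map between
suitable suspensions of the spaces.
We use the following results from gauge theory.

\begin{enumerate}
\item[(a)] (\cite{M-Pin}, \cite{M-K})
A spin rational homology sphere $Y$ determines a triple $\SWF(Y)=(X,m,n)$, up to
stable equivalence, where $X$ is of type SWF at level $m$.
We have $\SWF(S^3)=(S^0,0,0)$. If $Y$ is an integral homology sphere, then
$2n\in\Z$.

\item[(b)] (\cite{M-Pin}, \cite{M-K})
A spin cobordism $W$ from $Y_0$ to $Y_1$ with $b_1(W)=0$ induces a map
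$$
\Sigma^{-\frac{\sign(W)}{16}\HH}\SWF(Y_0)\to\Sigma^{b_2^+(W)\tR}\SWF(Y_1).
$$
On the $S^1$-fixed spheres it is given by a linear injection, so it is local.

\item[(c)] (\cite{St-Seifert}, \cite{St-sum})
There are maps in both directions between $\SWF(Y\sharp Y')$ and
$\SWF(Y)\wedge\SWF(Y')$ which are $G$-homotopy equivalences on the $S^1$-fixed
sets. These maps are local.

\item[(d)] (\cite{M-K})
Take $m$ even. Write the image of $\tilde K_G(X)\to\tilde K_G(X^{S^1})$ as an
ideal of $R(G)$ times the Bott class. The values of this ideal at $j$ form an
ideal $2^e\Z$, and by definition $\kappa(Y)=2e-2n$.
The Bott class has value $2^{m/2}$ at $j$. So in our notation
$\kappa(Y)=k(X)-m-2n$.

\item[(e)] (\cite{M-K})
Orient the Brieskorn spheres as links of singularities. Then
$\SWF(\Sigma(2,3,11))=(\widetilde G,0,0)$ and
$\SWF(\Sigma(2,3,7))=(\widetilde G,0,1/2)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main2}]
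For $\SWF(Y)=(X,m,n)$ we define
$$
\bar\kappa(Y)=\bar k(X)-m-2n .
$$
By Theorem~\ref{main1} this is unchanged by stable equivalence.

Spin surgeries along loops make $b_1(W)=0$ without changing $b_2^+(W)$ or
$\sign(W)$. So part 2 follows from (b) and the monotonicity of $\bar k$.
Applying part 2 in both directions shows that $\bar\kappa$ is invariant under
spin rational homology cobordism.

Additivity follows from (c) and Theorem~\ref{main1}.
The manifold $Y\sharp(-Y)$ bounds a spin rational homology ball, so
$\bar\kappa(-Y)=-\bar\kappa(Y)$.
Part 3 follows from (d) and part 3 of Theorem~\ref{main1}.

By (a), $\bar\kappa$ takes integer values on $\Theta^3_{\Z}$.
The maps $S^0\to\widetilde G\to S^{\tR}$ are local, and the first is
non-equivariantly null. Hence $0<\bar k(\widetilde G)\le1$, that is,
$\bar k(\widetilde G)=1$.
Now (e) gives the values in part 4, and with them surjectivity.
\end{proof}

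\begin{proof}[Proof of Theorem~\ref{main3}]
Removing a ball from $W$ gives a cobordism from $S^3$ to $\partial W$.
So $s(W)\ge0$ by Theorem~\ref{main2}.

The complement of the interiors of $W_1,\dots,W_r$ in $X$ is connected, because
each $\partial W_m$ is connected.
Remove from it neighborhoods of $r-1$ disjoint arcs which join the boundary
components. We obtain a spin manifold $W_0$ with
$\partial W_0=-(\partial W_1\sharp\cdots\sharp\partial W_r)$.
The numbers $b_2^+$ and $\sign$ are additive under gluing along rational homology
spheres. The boundary terms cancel by part 1 of Theorem~\ref{main2}. Hence
$$
b_2^+(X)+\frac{\sign(X)}8=s(W_0)+\sum_{m=1}^rs(W_m),
$$
and $s(W_0)\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
We use standard facts on Milnor fibers and nuclei, for which see \cite{GS}.
The manifold $M$ is spin, with $b_2^+(M)=2$, $\sign(M)=-8$ and
$\partial M=\Sigma(2,3,7)$. Thus $s(M)=2-1+0=1$, and the first inequality follows
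from Theorem~\ref{main3}.
If $0\le-\sign(X)\le16n$, it gives $b_2^+(X)\ge\frac3{16}|\sign(X)|$. Then
$$
b_2(X)=2b_2^+(X)+|\sign(X)|\ge\frac{11}8|\sign(X)| .
$$

The manifold $M$ embeds in $K3$, so $n$ disjoint copies of it embed in
$\sharp^nK3$. For this connected sum $b_2^++\sign/8=n$, so there can be no more.

Finally, put $Y=\sharp^n\Sigma(2,3,11)$, so that $\bar\kappa(Y)=n$.
Suppose $Y$ bounds a spin manifold $W$ whose form is a sum of $r$ hyperbolic
planes. Then $0\le s(-W)=r-n$.
Conversely, the nucleus of $K3$ is spin, its form is one hyperbolic plane, and
its boundary is $-\Sigma(2,3,11)$. A boundary connected sum of $n$ nuclei, with
the orientation reversed, realizes $r=n$.
\end{proof}

\end{document}
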